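\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title[BGG resolutions and vanishing below the rank]{BGG resolutions and vanishing below the rank for arbitrary Banach representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a classical theorem of Borel--Wallach and Zuckerman, a simple Lie group $G$ has no cohomology below its real rank with coefficients in $E\otimes V$, where $E$ is a non-trivial irreducible unitary representation and $V$ is finite dimensional. For trivial $V$, this was recently extended to lattices and to certain Banach spaces, and some restriction on the space is then unavoidable. We show that no restriction is needed if $V$ is irreducible and non-trivial. The vanishing holds for every isometric representation on every Banach space, both for $G$ and for all its lattices. The proof combines the Bernstein--Gelfand--Gelfand resolution with an integrability theorem for cocycles of non-uniform lattices, which is derived from exponential mixing.
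\end{abstract}

\maketitle

Many rigidity properties of a semisimple Lie group $G$ and of its lattices $\Ga$ are expressed by the vanishing of cohomology in low degrees. The coefficients are usually of the form $E\otimes V$. Here $V$ is a finite dimensional representation of $G$, and $E$ is a space of functions on which the group acts isometrically.

For simple $G$ and non-trivial irreducible unitary $E$, A.\ Borel and N.\ Wallach \cite{BW} and G.\ Zuckerman \cite{Zu} proved that $H^q_c(G,E\otimes V)=0$ for all $q$ below the real rank. It is a natural problem to extend this theorem to Banach spaces and to arbitrary lattices. There are two difficulties. A Banach representation cannot be decomposed into irreducible ones, and induction from a non-uniform lattice leads to cocycles which need not be integrable.

For trivial $V$ there has been much progress. U.\ Bader and R.\ Sauer \cite{BS1} treated unitary representations of all lattices, using the polynomial filling estimates of \cite{LY}. This was extended to $L^p$-spaces in \cite{BBBS}. The analogous statement for super-reflexive spaces is conjectured in \cite{BS2}, and in degree one it is proved in \cite{Op,LS}. It fails for general Banach spaces, since $H^1(\Ga,\ell^1_0(\Ga))\neq0$ for the space of summable functions with sum zero.

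For non-trivial $V$ and non-uniform $\Ga$, the induced cocycles grow exponentially in the cusps, and polynomial estimates do not give integrability. The results known to us concern special $E$. For $E=\mathbb C$, degree one is classical, see \cite[Chapter VII]{Ma}, and higher degrees were treated for congruence subgroups by J.-S.\ Li and B.\ Sun \cite{LiS} by means of automorphic forms. Unitary $E$ in degree one were studied in \cite{FH}.

In this article we solve the problem for non-trivial $V$. Let $V$ be irreducible, and let $r(V)$ be the sum of the real ranks of the simple factors of $G$ which act non-trivially on $V$. We prove that
$$
H^q_c(G,E\otimes V)=0\quad\text{and}\quad H^q(\Ga,E\otimes V)=0\qquad\text{for all }q<r(V).
$$
Here $\Ga$ is any irreducible lattice, and $E$ is any isometric representation of $G$, respectively of $\Ga$, on any Banach space. In particular, spaces of bounded or continuous functions are allowed.

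The first statement comes from the Bernstein--Gelfand--Gelfand (BGG) resolution, whose first $r(V)$ terms we show to be acyclic by a contraction argument. Contracting flows were used in a similar way for $L^p$-cohomology in \cite{Pa,BR}. For the second statement we prove that, below the rank, every induced cocycle is cohomologous to an integrable one. For trivial $V$, results of this type are due to \cite{BS1}. We reduce the question to split tori by an induction over Levi subgroups, following \cite{BBBS} and the sketch in \cite{BS2}. As in \cite{LY}, the geometric reason for integrability is that a random flat rarely visits the cusps. We exploit this through a decomposition of sparse sets into islands, which goes back to P.\ G\'acs and which we use in a form close to \cite{DRS}.

Section 1 collects the published results that we need. The theorem for $G$ is proved in Section 2. The last section deals with lattices, and it also extends the result to representations of small exponential growth.

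\section{Cohomology of semisimple groups and their lattices}

\subsection{The setting}\label{setting}
Throughout, $G$ is a connected semisimple Lie group with finite center and without compact factors, and $r$ is its real rank. We fix a minimal parabolic subgroup $P$ with Lie algebra $\fp=\mathfrak m\oplus\fa\oplus\fn$, so that $\fg=\bar\fn\oplus\fp$. The closed positive chamber is denoted by $\fa^+\subset\fa$. We write $\cU(\fg)=\bigcup_k\cU_k(\fg)$ for the complex enveloping algebra with its usual filtration.

All vector spaces are complex, the real case follows by complexification. Banach representations of $G$ are assumed to be strongly continuous. Finally, $V$ is a finite dimensional irreducible representation of $G$ and $r(V)$ is defined as above. Thus $r(V)=r$ if $G$ is simple and $V$ is non-trivial.

\subsection{Continuous and measurable cohomology}\label{cohom}
Let $E$ be a Banach representation of $G$ and $E^\infty$ its space of smooth vectors. Passing to $E^\infty$ does not change the continuous cohomology, and there is van Est's spectral sequence
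$$
H^i_c(G,E\otimes V)\otimes H^j_{dR}(G)\Longrightarrow H^{i+j}(\fg,E^\infty\otimes V),
$$
see \cite[Chapter III]{Gu}. The first non-zero group $H^i_c$ survives in it. Hence if $H^q(\fg,E^\infty\otimes V)$ vanishes for all $q<q_0$, then so does $H^q_c(G,E\otimes V)$.

We also use the cohomology $H^*_m(G,\cdot)$ of C.\ Moore \cite{Mo}. It is defined for Polish modules by means of Haar measurable cochains modulo null sets. For separable Fr\'echet modules, the natural map $H^*_c\to H^*_m$ is an isomorphism by \cite[Theorem A]{AM}.

\subsection{The BGG resolution}\label{bgg}
Choose a Cartan subalgebra of $\fg_{\mathbb C}$ containing $\fa$, and positive roots whose root spaces lie in $\fp_{\mathbb C}$. Each simple root then restricts on $\fa$ to zero or to a simple restricted root. Let $\lambda$ be the highest weight of $V^*$, let $\delta$ be half the sum of the positive roots, and put $w\cdot\lambda=w(\lambda+\delta)-\delta$.

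Let $W^{\fp}$ be the set of those $w$ in the Weyl group for which $w\cdot\lambda$ is the highest weight of a finite dimensional irreducible $\fp$-module $F_w$. By \cite{Ko}, $F_w$ occurs in $H^*(\fn,V^*)$, so it is a $P$-module. By \cite{Le}, there is an exact sequence of $\fg$-modules
\begin{equation}\label{res}
\dots\to M_1\to M_0\to V^*\to0,\qquad M_j=\bigoplus_{w\in W^{\fp},\ \ell(w)=j}\cU(\fg)\otimes_{\cU(\fp)}F_w .
\end{equation}
We define $q(V)$ as the least length of an element $w\in W^{\fp}$ such that $w\cdot\lambda\le0$ on $\fa^+$. Then
\begin{equation}\label{qr}
q(V)\ge r(V).
\end{equation}

Indeed, let $\ell(w)<r(V)$. The weight $\lambda-w\cdot\lambda$ is a combination of the simple roots occurring in a reduced word for $w$. The factors acting non-trivially on $V$ have $r(V)$ simple restricted roots, so one of these, say $\alpha$, is not the restriction of a root from that word. Define $H\in\fa^+$ by $\alpha(H)=1$ and by the vanishing of all other simple restricted roots. Then $(w\cdot\lambda)(H)=\lambda(H)$ is the largest eigenvalue of $H$ on $V^*$. This is positive, because $H$ acts diagonalizably and non-trivially, with real eigenvalues and with trace zero.

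\subsection{Induction from a lattice}\label{induction}
Let $\Ga\subset G$ be a lattice, $Y=G/\Ga$, and $\mu$ the invariant probability measure. For a separable isometric Banach representation $E$ of $\Ga$, the group $G$ acts by fiberwise isometries on the bundle $G\times_\Ga E\to Y$. We write $L^0$ for the Polish $G$-module of its measurable sections and $L^p$ for the $p$-integrable ones. Sections can be viewed as maps $f:G\to E$ with $f(x\gamma)=\gamma^{-1}f(x)$.

Choose a left $\Ga$-equivariant Borel map $\theta:G\to\Ga$ which takes finitely many values on each compact set. For a homogeneous cochain $c$ of $\Ga$ with values in $E\otimes V$, put
$$
\tilde c(g_0,\dots,g_q)(x)=(1\otimes x)\,c\big(\theta(x^{-1}g_0),\dots,\theta(x^{-1}g_q)\big).
$$
This is a Borel cochain of $G$ whose values are locally bounded sections. By Shapiro's lemma \cite[Theorem 6]{Mo}, we obtain an isomorphism
\begin{equation}\label{shapiro}
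H^q(\Ga,E\otimes V)\cong H^q_m(G,L^0\otimes V).
\end{equation}

\subsection{Exponential mixing}\label{mixing}
Assume that $\Ga$ is irreducible and non-uniform and contains the center of $G$. Fix a right invariant Riemannian metric on $G$. By \cite[Theorem 1.12 and Corollary 3.5]{KM}, there are $C,l,\kappa>0$ such that
$$
\Big|\int(g\varphi)\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-\kappa\operatorname{dist}(1,g)}\|\varphi\|_l\|\psi\|_l
$$
for smooth functions on $Y$, where $\|\cdot\|_l$ is the $L^2$-Sobolev norm of order $l$.

Let $U(\ep)\subset G$ be the open ball of radius $\ep$ around $1$. Let $Z\subset Y$ be open, $\ep\le1$, and $Z'=U(\ep/3)Z$. Mollifying the indicator function of $U(2\ep/3)Z$, we get a function $\varphi$ with $1_{Z'}\le\varphi\le1_{U(\ep)Z}$ and $\|\varphi\|_l=O(\ep^{-l})$. Hence
\begin{equation}\label{mix}
\mu(Z'\cap gZ')\le\mu(U(\ep)Z)^2+C\ep^{-2l}e^{-\kappa\operatorname{dist}(1,g)}.
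\end{equation}

\subsection{The opposition complex}\label{opp}
By a \emph{Levi subgroup} we mean the centralizer $L\subset G$ of a subspace $\fa_L\subset\fa$ which is defined by the vanishing of $s$ simple restricted roots, $0\le s\le r$. Thus $\dim\fa_L=r-s$. The ordered pairs of opposite proper parabolic subalgebras of the Lie algebra of $L$ are the simplices of the \emph{opposition complex} of $L$. It has dimension $s-1$, and its reduced homology vanishes in all lower degrees by \cite{vH}.

The vertices of each simplex are ordered by their types. The set $O_k$ of $k$-simplices is a finite union of orbits $L/L'$, where the $L'$ are Levi subgroups properly contained in $L$. The central subgroup $\exp\fa_L$ acts trivially on $O_k$.

\section{The contraction argument}

In this section, $\pi$ is an isometric representation of $G$ on a Banach space $E$. To apply the resolution \eqref{res}, we need a $\fg$-module which remembers the norm of $E$.

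\subsection{Distribution vectors}\label{distr}
We embed $E$ into the $E$-valued distributions on $G$ by sending $e$ to the function $g\mapsto\pi(g)e$. This is equivariant for right translations. Let $E_k$ be the space $\cU_k(\fg)E$ of distributions, and $\cE=\bigcup_kE_k$. The kernel of the surjection $\cU_k(\fg)\otimes E\to E_k$ is closed, so the quotient norm makes $E_k$ a Banach representation of $G$. Each $X\in\fg$ defines a bounded map $E_k\to E_{k+1}$. For $u\in E_k$ we have
$$
\exp(tX)u-u=\int_0^t\exp(\tau X)Xu\,d\tau,
$$
so the orbit map of $u$ is of class $C^1$ as a map to $E_{k+1}$.

Let $S$ be either $G$ or the identity component $P^0$ of $P$, let $\mathfrak s$ be its Lie algebra, and let $F$ be a finite dimensional $S$-module. The group $S$ acts on the complex $\La^*\mathfrak s^*\otimes\cE\otimes F$, which computes $H^*(\mathfrak s,\cE\otimes F)$. For a smooth path $s(\tau)$ from $1$ to $s$, Cartan's formula gives
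$$
s-1=dh_s+h_sd,\qquad h_s=\int_0^1s(\tau)\,\iota\big(s(\tau)^{-1}\dot s(\tau)\big)\,d\tau .
$$
Let $\varphi$ be a smooth probability density with compact support in a coordinate ball of $S$, and put $T_\varphi=\int\varphi(s)s\,ds$. On this ball, the paths can be chosen to depend smoothly on $s$. Averaging, we get
\begin{equation}\label{homotopy}
1-T_\varphi=dh+hd .
\end{equation}
The insertion operators $\iota$ involve no differentiation. Therefore $h$ is bounded on each $\La^*\mathfrak s^*\otimes E_k\otimes F$, and it preserves cochains with values in $E^\infty\otimes F$.

For $S=G$, the operator $T_\varphi$ maps all cochains to cochains with values in $E^\infty\otimes F$. So \eqref{homotopy} shows that
\begin{equation}\label{smooth}
H^*(\fg,E^\infty\otimes V)\cong H^*(\fg,\cE\otimes V).
\end{equation}
For $S=P^0$, it removes exactly those derivatives which may be expanded by $\exp\fa^+$. This is the point of the next proof.

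\begin{prop}\label{contract}
Let $F$ be a finite dimensional $P^0$-module on which some $H\in\fa^+$ acts by a scalar $-\nu<0$. Then $H^q(\fp,\cE\otimes F)=0$ for all $q$.
\end{prop}

\begin{proof}
Fix a density $\varphi$ on $P^0$ as above and put $T_t=\exp(tH)\circ T_\varphi$ for $t\ge0$. This is the operator associated to a translate of $\varphi$, so it satisfies an identity \eqref{homotopy}. We claim that its norm on $\La^*\fp^*\otimes E_k\otimes F$ is at most $C_ke^{-t\nu}$.

It suffices to estimate $T_t(\eta\otimes ue\otimes f)$ in terms of $\|e\|$, where $\eta$, $u$ and $f$ run through bases of $\La^*\fp^*$, $\cU_k(\fg)$ and $F$. We have
$$
T_\varphi(\eta\otimes ue\otimes f)=\int_{P^0}\varphi(p)\;p\eta\otimes(\Ad(p)u)\pi(p)e\otimes pf\;dp .
$$
We expand the integrand in bases, using for $\cU_k(\fg)$ a basis of products $\bar uu'$ with $\bar u\in\cU_k(\bar\fn)$ and $u'\in\cU(\fp)$. This gives a finite sum of terms $\eta'\otimes\bar uu'\pi(\psi)e\otimes f'$, with $\psi\in C_c^\infty(P^0)$ independent of $e$. Moreover, $u'\pi(\psi)=\pi(\psi')$ for some $\psi'\in C_c^\infty(P^0)$, and this is a bounded operator on $E$. Now $\exp(tH)$ acts on $\La^*\fp^*$ and on $\cU_k(\bar\fn)$ diagonally in fixed bases, with eigenvalues in $(0,1]$. It acts isometrically on $E$ and by $e^{-t\nu}$ on $F$. The claim follows.

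Any cocycle $z$ has values in some $E_k\otimes F$. Choose $t$ such that $C_ke^{-t\nu}<1$, and let $h$ be the homotopy for $T_t$. Since $d$ is bounded from level $k$ to level $k+1$, the sum $z'=\sum_{j\ge0}T_t^jz$ is a cocycle. Hence $z=(1-T_t)z'=dhz'$.
\end{proof}

\begin{thm}\label{group}
For every isometric Banach representation $E$ of $G$, we have $H^q_c(G,E\otimes V)=0$ for $q<q(V)$, and in particular for $q<r(V)$.
\end{thm}

\begin{proof}
For the summands of \eqref{res}, Shapiro's lemma for Lie algebras gives
$$
\operatorname{Ext}^*_{\fg}\big(\cU(\fg)\otimes_{\cU(\fp)}F_w,\cE\big)=H^*(\fp,\cE\otimes F_w^*).
$$
An element $H\in\fa$ acts on $F_w^*$ by $-(w\cdot\lambda)(H)$. Thus Proposition \ref{contract} shows that $\operatorname{Ext}^*_{\fg}(M_j,\cE)=0$ for $j<q(V)$. Shifting degrees along \eqref{res}, we conclude that $H^q(\fg,\cE\otimes V)=\operatorname{Ext}^q_{\fg}(V^*,\cE)$ vanishes for $q<q(V)$. The theorem now follows from \eqref{smooth}, Section \ref{cohom} and \eqref{qr}.
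\end{proof}

\section{The passage to lattices}

Theorem \ref{group} applies to the module $L^1$, whereas \eqref{shapiro} involves $L^0$. We shall compare the two through an intermediate module. Up to and including Theorem \ref{integrable}, the lattice $\Ga$ is as in Section \ref{mixing}, and $E$ is a separable isometric representation of $\Ga$.

\subsection{Tame sections}\label{tame}
Put $\cL=\bigcap_{1\le p<\infty}L^p$ and
$$
R_k=2^{(3/2)^k},\qquad U_k=U(e^{-R_k}).
$$
A sequence of numbers is \emph{rapidly decreasing} if it is $O(R_k^{-e})$ for every $e$. A sequence of open sets $Z_k\subset Y$ is \emph{thin} if $\mu(U_kZ_k)$ is rapidly decreasing. We write $Z_{\ge k}=\bigcup_{j\ge k}Z_j$. A section $f\in L^0$ is called \emph{tame} if there is a thin sequence such that
$$
f\cdot1_{Y\setminus Z_{\ge k}}\in\cL\qquad\text{for all }k.
$$
The termwise union of two thin sequences is thin, so the tame sections form a vector space $\cM\supset\cL$. We need three further properties.

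\emph{First}, $\cM$ is $G$-invariant. More generally, let $A_k\subset G$ be finite sets whose cardinality is bounded by a fixed power of $R_k$, and suppose that $\|\Ad(g^{-1})\|\le e^{R_{k+1}-R_k}$ for $g\in A_k$ and large $k$. Then $U_{k+1}A_k\subset A_kU_k$ for large $k$. Hence
\begin{equation}\label{shift}
(Z_k)\text{ thin}\quad\Longrightarrow\quad Z'_{k+1}=A_kZ_k\text{ defines a thin sequence.}
\end{equation}

\emph{Second}, locally bounded sections are tame. Indeed, we can take for $Z_k$ the complement of a compact set so large that $\mu(U(1)Z_k)\le e^{-R_k}$.

\emph{Third}, $\cL$ is a Borel subset of $L^0$, and $\cM$ is an analytic one. To see the latter, encode open sets by subsets of a countable basis of $Y$. The quantities $\mu(U_kZ_k)$ and $\int_{Y\setminus Z_{\ge k}}|f|^pd\mu$ are Borel functions of $f$ and of the codes. So $\cM$ is the projection of a Borel set.

\subsection{Cochains on split tori}\label{cubes}
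Let $\La=\{a^n:n\in\mathbb Z^m\}$ be a discrete subgroup of $\exp\fa$ of rank $m\ge1$, with basis $a_1,\dots,a_m$. We write $|n|$ for the maximum norm. As a $\La$-module, $V$ is a sum of positive characters. We fix one of them, denote its value on $a^n$ by $\chi(n)$, and twist the action of $\La$ on $L^0$ by it.

The cohomology of $\La$ is computed by the Koszul complex of the operators $a_i^{-1}-1$. Its $t$-cochains are families $c=(c_I)$ indexed by the $t$-element subsets of $\{1,\dots,m\}$, and we put $|c|=\sum_I|c_I|$. Let $(n,I)$ be the cell of the cubical decomposition of $\mathbb R^m$ with least vertex $n$ and directions $I$. For $y\in Y$, the formula
$$
c^y(n,I)=(a^{-n}c_I)(y)
$$
defines a cellular cochain with values in the fiber over $y$. We have $(dc)^y=d(c^y)$ and
$$
\chi(n)\,|c^y(n,I)|=|c_I(a^ny)| .
$$
Accordingly, we measure cellular cochains on finite subcomplexes by the norm $\|u\|=\sum\chi(n)|u(n,I)|$. In spite of the exponential weight, they can be corrected on a cube at linear cost.

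\begin{lem}\label{box}
Let $B\subset\mathbb R^m$ be a lattice cube of side $R\ge2$, and let $u$ be a cochain of degree $t<m$ on $B$ with values in a Banach space. There is a $(t-1)$-cochain $b$ on $B$, vanishing on $\partial B$, such that
$$
\|u-db\|\le CR\,\big(\|u|_{\partial B}\|+\|du\|\big).
$$
Here $b=0$ if $t=0$, and $C$ depends only on $m$ and $\chi$. The map $u\mapsto b$ is given by a matrix which depends only on $m,t,R$ and $\chi$.
\end{lem}

\begin{proof}
Consider first the relative cochain complex of the interval $[0,R]$, and label the edge $[x,x+1]$ by $x$. If $\chi(1)\le1$, put $hv(x)=\sum_{x'<x}v(x')$ for a $1$-cochain $v$ and $0<x<R$, and let $\Pi v$ be the total sum of $v$ placed on the last edge. If $\chi(1)>1$, put $hv(x)=-\sum_{x'\ge x}v(x')$ and place the total sum on the first edge. Let $\Pi=0$ in degree zero. In both cases $dh+hd=1-\Pi$. Values are never moved to cells of larger weight, so $\|h\|\le R$ and $\|\Pi\|\le1$.

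The relative complex of $(B,\partial B)$ is a tensor product of $m$ such complexes. With the usual signs, the operator
$$
h_B=\sum_{i=1}^m\Pi^{\otimes(i-1)}\otimes h\otimes1^{\otimes(m-i)}
$$
satisfies $dh_B+h_Bd=1-\Pi^{\otimes m}$ and $\|h_B\|\le mR$. Note that $\Pi^{\otimes m}$ vanishes in degrees below $m$. Write $u=u'+u''$, where $u'$ is supported on $\partial B$ and $u''$ vanishes there, and put $b=h_Bu''$. Then $u-db=u'+h_B(du-du')$, which gives the estimate.
\end{proof}

\begin{prop}\label{torus}
We have $H^t(\La,(\cM/\cL)\otimes V)=0$ for $t<m$.
\end{prop}

\begin{proof}
We may replace $V$ by a character $\chi$. Let $c$ be a $t$-cochain with tame components such that $v=dc$ has components in $\cL$. We have to find a tame cochain $b$ such that $c-db$ has components in $\cL$. Let $(Z_k)$ be a thin sequence which works for all components of $c$. Put
$$
\rho_k=\lceil R_k^{5/4}\rceil,\qquad N_\rho Z=\bigcup_{|n|\le\rho}a^nZ .
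$$
We consider indices $k\ge k_0$, where $k_0$ is large. In particular, we may assume that $\rho_{k+1}\ge5\rho_k$ and that $a^{-n}U_{k+1}a^n\subset U(e^{-R_k}/3)$ for $|n|\le10\rho_k$.

\emph{Step 1: the exceptional sets.} Define open sets by $D_{k_0}=\emptyset$ and
\begin{equation}\label{Dk}
D_{k+1}=N_{5\rho_k}Z_k\ \cup\bigcup_{\rho_k<|n|\le10\rho_k}(D_k\cap a^nD_k).
\end{equation}
We claim that they form a thin sequence. Put $p_k=\mu(U_kD_k)$. Since $\operatorname{dist}(1,a^n)$ grows linearly in $|n|$, the estimate \eqref{mix} gives, for some $\kappa'>0$,
$$
p_{k+1}\le(21\rho_k)^m\big(\mu(U_kZ_k)+p_k^2+Ce^{2lR_k-\kappa'\rho_k}\big)\le R_k^{2m}p_k^2+\ep_k .
$$
Here $\ep_k$ is rapidly decreasing and independent of $k_0$. We take $k_0$ so large that $R_k\ge8$ and $\ep_k\le\frac12R_{k+1}^{-8m}$ for $k\ge k_0$. If $p_k\le R_k^{-e}$ with $e\ge8m$, then
$$
R_k^{2m}p_k^2\le R_k^{-7e/4}=R_{k+1}^{-7e/6}\le\tfrac12R_{k+1}^{-e-1}.
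$$
By induction, $p_k\le R_k^{-8m}$ for all $k\ge k_0$. Moreover, if the bound with an exponent $e\ge8m$ holds for all large $k$, then so does the bound with exponent $e+1$. This proves the claim.

\emph{Step 2: the corrections.} For $y\in Y$ let $D_k(y)=\{n:a^ny\in D_k\}$. If $n\in D_k(y)\setminus D_{k+1}(y)$, then by \eqref{Dk} there is no $n'\in D_k(y)$ with $\rho_k<|n-n'|\le10\rho_k$. So $|n-n'|\le\rho_k$ is an equivalence relation on $D_k(y)\setminus D_{k+1}(y)$, and different classes are more than $10\rho_k$ apart. To each class we attach the cube of side $4\rho_k$ centered at its lexicographically least point. These cubes are disjoint, they cover $D_k(y)\setminus D_{k+1}(y)$, and their boundaries do not meet $D_k(y)$.

Starting from $c_{k_0}=c$, we define cochains $b_k$ and $c_{k+1}=c_k-db_k$ as follows. On each of the cubes, $b_k^y$ is obtained from $c_k^y$ by Lemma \ref{box}, and elsewhere it is zero. This rule is measurable in $y$ and commutes with translations, so it defines a cochain $b_k$ with components in $L^0$. Clearly $dc_k=v$ for all $k$. Since $b_k^y$ vanishes on the boundaries of the cubes, $db_k^y$ is supported in the cubes as well. In particular, $b_k$ and $db_k$ vanish outside $\Omega_k=N_{2\rho_k}D_k$.

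By Step 1, $\mu(\Omega_k)$ is rapidly decreasing. So $b=\sum_kb_k$ is almost everywhere a finite sum, and $c_k\to c-db$ almost everywhere.

\emph{Step 3: integrability of $c-db$.} Put
$$
X_k=D_k\cup N_{\rho_k}Z_{\ge k},\qquad u_k=|c_k|\cdot1_{Y\setminus X_k}.
$$
Then $u_{k_0}$ has finite moments of all orders, since $c$ is tame. We claim that
\begin{equation}\label{rec}
u_{k+1}\le u_k+C\rho_k\,1_{\Omega_k}\sum_{|n|\le4\rho_k}(u_k+|v|)\circ a^n .
\end{equation}
Let $y\notin X_{k+1}$. Then $y\notin D_{k+1}$ and $y\notin N_{5\rho_k}Z_{\ge k}$. If the origin lies in none of the cubes for $y$, then $y\notin D_k$. Hence $y\notin X_k$, and $c_{k+1}(y)=c_k(y)$.

Suppose now that the origin lies in a cube $B$. Then $y\in\Omega_k$. Each vertex $n$ of $\partial B$ satisfies $|n|\le4\rho_k$ and $n\notin D_k(y)$, so $a^ny\notin X_k$. Thus Lemma \ref{box} bounds the contribution of the cells $(0,I)\subset B$ by the second term in \eqref{rec}. If some cell $(0,I)$ is not contained in $B$, then $0\in\partial B$ and $y\notin X_k$. The values on such cells are unchanged, so they contribute at most $u_k(y)$. This proves \eqref{rec}.

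Fix $1\le p<\infty$. Since $\prod_{j<k}R_j\le R_k^2$, iterating \eqref{rec} shows that $\|u_k\|_{2p}$ is bounded by a fixed power of $R_k$. Applying H\"older's inequality to \eqref{rec}, we then get
$$
\|u_{k+1}\|_p\le\|u_k\|_p+O\big(R_k^{C'}\mu(\Omega_k)^{1/(2p)}\big)
$$
for some $C'$. The error terms are summable, so $\|u_k\|_p$ is bounded. Also $\mu(X_k)$ is rapidly decreasing, so $u_k\to|c-db|$ almost everywhere. By Fatou's lemma, $c-db$ has components in $\cL$.

\emph{Step 4: tameness of $b$.} By \eqref{shift}, the sets $Z'_{k+1}=\Omega_k\cup N_{\rho_k}Z_k$ form a thin sequence. Fix $j>k_0$ and let $y\notin Z'_{\ge j+1}$. Then $b(y)=\sum_{k<j}b_k(y)$. Since $\sum_{k_0\le k<j}4\rho_k\le\rho_j$, the construction gives
$$
|b(y)|\le C_j\sum_{|n|\le\rho_j}|c(a^ny)|
$$
with $C_j$ independent of $y$. None of these points $a^ny$ lies in $Z_{\ge j}$. Hence $b\cdot1_{Y\setminus Z'_{\ge j+1}}$ has components in $\cL$, and $b$ is tame.
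\end{proof}

\subsection{Measurable families}\label{families}
To pass from tori to $G$, we need the last result with parameters. We use universally measurable maps between standard Borel spaces, which are closed under composition. By the Jankov--von Neumann theorem, an analytic subset of a product has a universally measurable section over its projection, see \cite[18.1 and 21.10]{Ke}.

For a standard Borel space $S$, let $\cQ(S)$ be the group of universally measurable maps $S\to L^0\otimes V$ with values in $\cM\otimes V$, modulo those with values in $\cL\otimes V$. The pairs $(c,b)$ of tame cochains for which $c-db$ has components in $\cL$ form an analytic set. So $b$ can be chosen as a universally measurable function of $c$, and Proposition \ref{torus} implies
\begin{equation}\label{param}
H^t(\La,\cQ(S))=0\qquad\text{for all $S$ and all }t<m.
\end{equation}

Let $L\subset G$ be a closed subgroup. Consider a contravariant functor $\cF$ from standard Borel spaces to abelian groups, together with a natural action of the group of Borel maps $S\to L$ on $\cF(S)$. Examples are $\cQ$ and, for a Borel $L$-space $O$, the functor $\cQ^O(S)=\cQ(S\times O)$ with the diagonal action. The usual inhomogeneous differential on the groups $\cF(L^j)$ defines cohomology groups $H^j(L,\cF)$, and short exact sequences of functors give long exact sequences.

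Two standard facts carry over to this setting. The center of $L$ acts trivially on $H^*(L,\cF)$, and for a closed subgroup $L'\subset L$ we have
\begin{equation}\label{sh2}
H^*(L,\cQ^{L/L'})\cong H^*(L',\cQ).
\end{equation}
Indeed, once a Borel section of $L\to L/L'$ is chosen, the usual chain maps and homotopies involve only finite sums, the group action, and composition with Borel maps.

\begin{thm}\label{integrable}
Let $c$ be a cocycle of $\Ga$ of degree $q<r$ with values in $E\otimes V$. Then $\tilde c$ is cohomologous in $H^q_m(G,L^0\otimes V)$ to a measurable cocycle with values in $\cL\otimes V$.
\end{thm}

\begin{proof}
The values of $\tilde c$ are locally bounded and hence tame. So it suffices to show that $H^q(G,\cQ)=0$. We prove by induction on the number $s$ from Section \ref{opp} that $H^t(L,\cQ)=0$ for all $t<r$ and all Levi subgroups $L$. Put $m=r-s$ and choose a lattice $\La\cong\mathbb Z^m$ in $\exp\fa_L$.

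The augmented chain complex of the opposition complex of $L$ has a contracting homotopy in degrees at most $s-2$. Constructing it degree by degree with the Jankov--von Neumann theorem, we may assume that it assigns finite chains to simplices in a universally measurable way. Its transpose $h$ then acts on the groups $\cQ(S\times O_k)$. Hence the simplicial coboundary $\partial^*$ gives an $L$-equivariant exact sequence
\begin{equation}\label{seq}
0\to\cQ\to\cQ^{O_0}\to\dots\to\cQ^{O_{s-1}}\to\cF\to0,
\end{equation}
where $\cF$ is the cokernel. For $s=0$ we put $\cF=\cQ$.

Since $\La$ acts trivially on the sets $O_k$, it commutes with $h$. For $s>0$, the map $\partial^*h$ is thus a $\La$-equivariant projection of $\cQ(S\times O_{s-1})$ onto the image of $\partial^*$, and $\cF(S)$ is a direct summand of this $\La$-module. In all cases, \eqref{param} shows that $H^t(\La,\cF(S))=0$ for $t<m$.

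As $\La$ is central in $L$, the Koszul complexes of $\La$ with coefficients in the groups $\cF(L^j)$ form a double complex. We have just seen that its total cohomology vanishes in degrees below $m$. Its other spectral sequence has the terms $H^i(\La,H^j(L,\cF))$. If $j$ is the least degree with $H^j(L,\cF)\ne0$, then the term $H^0(\La,H^j(L,\cF))=H^j(L,\cF)$ survives. Consequently $H^j(L,\cF)=0$ for $j<m$.

By \eqref{sh2} and the induction hypothesis, the functors $\cQ^{O_k}$ have no cohomology in degrees below $r$. So for $t<r$, the sequence \eqref{seq} gives $H^t(L,\cQ)\cong H^{t-s}(L,\cF)$. This vanishes because $t-s<m$.
\end{proof}

We can now combine the two parts of the argument.

\begin{thm}\label{main}
Let $G$ and $V$ be as in Section \ref{setting}, let $\Ga\subset G$ be an irreducible lattice, and let $E$ be an isometric representation of $\Ga$ on an arbitrary Banach space. Then
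$$
H^q(\Ga,E\otimes V)=0\qquad\text{for all }q<r(V).
$$
More precisely, this holds for $q<\min(r,q(V))$, and for all $q<q(V)$ if $\Ga$ is cocompact.
\end{thm}

\begin{proof}
Adjoining the finite center of $G$ to $\Ga$ and inducing $E$ does not change the cohomology, so we may assume that $\Ga$ contains the center. A cocycle $c$ takes countably many values, so we may also assume that $E$ is separable.

If $\Ga$ is cocompact, then $\tilde c$ has values in $L^1\otimes V$. Otherwise, Theorem \ref{integrable} replaces it by a cohomologous cocycle with this property. Now $L^1$ is a separable isometric Banach representation of $G$. Its inclusion into $L^0$ is continuous and injective, so its Borel structure is the induced one. Hence our cocycle defines a class in $H^q_m(G,L^1\otimes V)$. This group is zero by Section \ref{cohom} and Theorem \ref{group}. Thus the class of $\tilde c$ vanishes, and $c$ is a coboundary by \eqref{shapiro}.
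\end{proof}

Since all Banach spaces are allowed, the theorem implies a stronger form of itself. Fix a word length $|\gamma|$ on $\Ga$.

\begin{cor}\label{growth}
There is $\ep>0$ such that $H^q(\Ga,E\otimes V)=0$ for $q<r(V)$ and for every Banach representation $(\pi,E)$ of $\Ga$ with $\sup_\gamma e^{-\ep|\gamma|}\|\pi(\gamma)\|<\infty$.
\end{cor}

\begin{proof}
Lattices in $G$ are of type $FP_\infty$, see \cite{BoS} for the arithmetic case and \cite{GR} for rank one. So $V^*$ has a resolution $F_*$ by finitely generated free $\mathbb C\Ga$-modules, and $\operatorname{Hom}_\Ga(F_*,E)$ computes $H^*(\Ga,E\otimes V)$. We show by induction that the complex $\hat F_*=\ell^1(\Ga)\otimes_{\mathbb C\Ga}F_*$ has no homology in degrees $0\le q<r(V)$.

If this holds below $q$, then there is a module projection $\Pi$ of $\hat F_q$ onto the cycles $K_q$. The quotient of $K_q$ by the closure of the boundaries is an isometric representation, and $\Pi$ induces a cocycle with values in it. By Theorem \ref{main} this is a coboundary, so it vanishes on $K_q$. Hence the boundaries are dense in $K_q$. Approximating the images of a basis, we find a module map $\tau:\hat F_q\to\hat F_{q+1}$ with $\|\Pi-\partial\tau\|<1$. Then $\partial\tau$ is invertible on $K_q$, so every cycle is a boundary.

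Thus $\hat F_*$ has a contracting homotopy in degrees below $r(V)$. Approximate it by matrices $h$ over $\mathbb C\Ga$ such that $T=1-\partial h-h\partial$ has $\ell^1$-norm at most $1/2$ in these degrees. The entries of $T$ are supported in a ball of some radius $R$, and we choose $\ep$ with $e^{\ep R}<2$. For the equivalent norm $\sup_\gamma e^{-\ep|\gamma|}\|\pi(\gamma)e\|$ on $E$, we have $\|\pi(\gamma)\|\le e^{\ep|\gamma|}$. So the transpose $T^*$ is a strict contraction on cochains, and every cocycle $z$ equals $dh^*\sum_{j\ge0}(T^*)^jz$.
\end{proof}

\subsection{Remark}
The last proof bounds the norm of a primitive by a constant times the norm of the cocycle, with one constant for all isometric $E$. Taking $E=\ell^p(\Ga/\Ga')$, we get linear filling inequalities for cocycles with coefficients in $V$, uniformly in all subgroups $\Ga'$ and in $1\le p\le\infty$. For an action of $\Ga$ by bi-Lipschitz maps on a compact metric space, the corollary applies to H\"older functions of small exponent.

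The bound $r(V)$ cannot be improved in general. For $G=SL(2,\mathbb R)^r$ and $V$ non-trivial on each factor, a suitable discrete series representation $E$ has $H^r_c(G,E\otimes V)\ne0$. The same happens for $SL(3,\mathbb R)$, the adjoint representation, and a suitable tempered $E$, see \cite[II.5 and III.5]{BW}. Finally, Theorem \ref{integrable} also holds for trivial $V$. In that case $q(V)=0$, however, so our results do not decide the conjecture of \cite{BS2} on super-reflexive spaces.

\end{document}
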